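\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{theorem}{Theorem}

\def\geq{\geqslant}
\def\leq{\leqslant}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\g{\mathfrak{g}}
\def\cZ{\mathcal{Z}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\newcommand*{\diff}{\mathop{}\!\mathrm{d}}

\title{Countable Lebesgue spectrum for smooth time-changes\\ of nilflows of arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(\varphi_t)_{t\in\R}$ be the nilflow generated by $X\in\g$ on a compact nilmanifold $M=\Gamma\backslash G$ of any step and dimension, and let $(\varphi^\tau_t)_{t\in\R}$ be its time-change by a positive function $\tau\in C^\infty(M)$. We show that, for Lebesgue almost every $X$ and for every $\tau$, either $\tau$ is cohomologous to a constant or $(\varphi^\tau_t)_{t\in\R}$ has countable Lebesgue spectrum. The proof uses neither renormalization nor square-integrability of correlations. For a class of nilmanifolds of step at least $3$, which includes the suspensions of skew-shifts, the same method needs no arithmetic condition: for every ergodic nilflow the spectrum is countable Lebesgue as soon as the top component of $\tau$ is not an $L^2$-coboundary.
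\end{abstract}

\section{Introduction}

\subsection{Nilflows and their time-changes}

A \emph{nilflow} is the action of a one-parameter subgroup on a compact quotient $M=\Gamma\backslash G$ of a nilpotent Lie group. Nilflows and horocycle flows are the two basic homogeneous models of \emph{parabolic} dynamics. The ergodic theory of nilflows is classical \cite{AGH}. An ergodic nilflow is uniquely ergodic. Its spectrum is discrete on the functions which come from the abelianization, and countable Lebesgue on their orthogonal complement.

A central question about parabolic flows is what remains of this picture, and what is gained, when the algebraic structure is removed. The first test is provided by smooth \emph{time-changes}, in which the generator $X$ is replaced by $X/\tau$ for a positive function $\tau$. If $\tau$ is cohomologous to a constant, the time-change is called \emph{trivial} and nothing new happens. Otherwise, the discrete spectrum is expected to disappear.

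Avila, Forni and Ulcigrai \cite{AFU} proved that non-trivial time-changes of ergodic Heisenberg nilflows are mixing, for $\tau$ in a dense class. This was extended to quasi-abelian filiform nilflows by Ravotti \cite{Rav1}, and to all ergodic nilflows of step at least $2$ by Avila, Forni, Ravotti and Ulcigrai \cite{AFRU}. In these works $\tau$ is a trigonometric polynomial along suitable toral fibres. In the Heisenberg case, Forni and Kanigowski obtained rates of mixing for generic $\tau$ under Diophantine conditions \cite{FK1}, and multiple mixing for frequencies of bounded type \cite{FK2}.

\subsection{Quantitative mixing and spectrum}

A probability preserving flow has \emph{countable Lebesgue spectrum} if its action on the square-integrable functions of zero mean is unitarily equivalent to a countably infinite sum of copies of the translation action on $L^2(\R)$. This property implies mixing, and it determines the flow up to spectral isomorphism.

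\subsubsection{Time-changes of horocycle flows}
Here the theory is well developed. Smooth time-changes are mixing by Marcus \cite{Mar}, with a polynomial rate by Forni and Ulcigrai \cite{FU}; see \cite{Rav2} for precise asymptotics. Kanigowski and Ravotti proved polynomial $3$-mixing in \cite{KR1}, and later polynomial mixing of all orders \cite{KR2}. The conjecture of Katok and Thouvenot \cite{KT} that the spectrum is countable Lebesgue was settled in \cite{FU,TdA1,FFK}. All these results rest on the fact that a geodesic arc is sheared along the flow at a linear speed, at every point and with a fixed sign.

\subsubsection{Time-changes of nilflows}
Time-changes of higher step nilflows are singled out in \cite{KR1} as a next target for quantitative shearing arguments. The analogue of the Katok--Thouvenot conjecture was proposed in \cite{AFU} for Heisenberg nilflows; see Question (e) there, and Questions (a)--(c) on general smooth generators and general nilmanifolds.

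There are three difficulties. First, the shear is an ergodic integral of a function of zero mean. It has size $\sqrt t$ and it changes sign, and for this reason the approach of \cite{FU,FFK} through square-integrable correlations breaks down, as is explained in \cite{FK1}. Second, no renormalization is known in higher step, and the resulting lack of lower bounds for ergodic integrals on large sets is identified in \cite{AFRU} as the main obstacle to further progress. Third, if $\tau$ is merely smooth, its ergodic integrals may be flat along transverse arcs.

\subsection{Statement of the main results}

In this paper we prove the analogue of the Katok--Thouvenot conjecture for almost every nilflow on every nilmanifold. To our knowledge, the spectral type of mixing time-changes was not known for any nilflow of step at least $3$.

Let $G$ be a connected, simply connected nilpotent Lie group, with Lie algebra $\g$ and lower central series $\g=\g_1\supset\dots\supset\g_k\supsetneq\g_{k+1}=0$. Let $\Gamma$ be a lattice, let $\mu$ be the Haar probability measure on $M=\Gamma\backslash G$, and let $\varphi_t(p)=p\exp(tX)$, where $X\in\g$. Generators of time-changes are always normalized by $\int_M\tau\diff\mu=1$.

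\begin{theorem}\label{thm:main}
For Lebesgue almost every $X\in\g$ the following holds. For every positive $\tau\in C^\infty(M)$, either $\tau-1$ is an $L^2$-coboundary, so that $(\varphi^\tau_t)$ is isomorphic to $(\varphi_t)$, or $(\varphi_t^\tau)$ has countable Lebesgue spectrum.
\end{theorem}

The set of full measure does not depend on $\tau$. For $k\geq2$ the second alternative holds on an explicit open and dense set of generators, see Remark \ref{rem:crit}. Some condition on $X$ is necessary. Indeed, Fayad \cite{Fay} constructed smooth mixing time-changes of Liouvillean flows on $\T^3$ with singular spectrum, and these lift to any nilmanifold with abelianization $\T^3$.

In higher step, the condition on $X$ can often be dropped if the time-change is non-trivial in the last layer. Let $\bar\tau$ denote the average of $\tau$ along the orbits of $\exp\g_k$.

\begin{theorem}\label{thm:all}
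Assume that $k\geq3$ and $\dim\g_k=1$. Let $X$ generate an ergodic nilflow, with $[X,[X,\g_{k-2}]]\neq0$. If $\tau\in C^\infty(M)$ is positive and $\tau-\bar\tau$ is not an $L^2$-coboundary, then $(\varphi^\tau_t)$ has countable Lebesgue spectrum.
\end{theorem}

For instance, the special flow over the skew-shift $(x_1,x_2,x_3)\mapsto(x_1+\alpha,x_2+x_1,x_3+x_2)$ of $\T^3$ under the roof $2+\cos2\pi x_3$ has countable Lebesgue spectrum for \emph{every} irrational $\alpha$ (Remark \ref{rem:ex}).

The idea of the proof is to follow the shear in two directions at once. Take $Y\in\g_{k-1}$ and $Z=[Y,X]$. The derivatives along $Z$ and $Y$ of the ergodic integral of $\tau$ are, up to a negligible term,
$$
\int_0^tZ\tau\circ\varphi_s\diff s\qquad\text{and}\qquad\int_0^ts\,Z\tau\circ\varphi_s\diff s .
$$
One should compare them with a Brownian motion and its integral: each of them keeps changing sign, but the pair is transient. We show that, after removing one small set of endpoints, \emph{every} orbit segment of length between $T^{1-\eps}$ and $T$ is strongly sheared in one of the two directions (Proposition \ref{prop:shear}). The correlations of the truncated observables are then negligible in this whole range of times. The truncation is not small enough for square-integrability, but it is small enough to make the corresponding pieces of the spectral measure summable in $L^1$.

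The triples $(X,Y,Z)$ and the induction along central quotients come from \cite{AFRU}, and the leaves tangent to $Y$ and $Z$ were used in \cite{FK1}. Thin flow boxes were used to bound the spectral multiplicity from below in \cite{FFK}. Lemma \ref{lem:sard} is in the spirit of the proof of Sard's theorem and of Bulinskaya's lemma on double zeros of random processes \cite{Bul}. The last step of Lemma \ref{lem:flat} adapts the counting of pairs of points used for Furstenberg sets in \cite{Wol}.

We do not obtain an explicit Diophantine condition in Theorem \ref{thm:main}. The reason is that the fourth moment estimates of Appendix \ref{sec:app}, which take the place of renormalization, are proved on average over $X$.

\section{Definitions and basic properties}

We write $A\ll B$ or $A=O(B)$ if $|A|\leq CB$, where $C$ may depend on the flow and on fixed smooth functions, but not on points or time scales. We put $\la s\ra=1+|s|$. Norms $\|\cdot\|_q$ and scalar products $\la\cdot,\cdot\ra$ on $M$ refer to $\mu$.

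\subsection{Time-changes and spectral measures}

Let $S_tf=\int_0^tf\circ\varphi_s\diff s$ and $A_tf=S_tf/t$. We call $f$ an \emph{$L^2$-coboundary} if there is $\xi\in L^2(M)$ with $S_tf=\xi\circ\varphi_t-\xi$ for all $t$. The time-change generated by $\tau>0$ is defined by
$$
\varphi^\tau_t(p)=\varphi_u(p),\qquad\text{where } S_u\tau(p)=t .
$$
It preserves $\mu^\tau=\tau\mu$, and it is ergodic if $(\varphi_t)$ is. Generators which differ by a coboundary give isomorphic flows \cite[\S9]{Kat}.

For $f,g\in L^2(M)$, the spectral measure $\nu_{f,g}$ is defined by
$$
\int_\R e^{i\lambda t}\diff\nu_{f,g}(\lambda)=C_{f,g}(t):=\int_Mf\circ\varphi^\tau_t\cdot\bar g\diff\mu^\tau .
$$
For $w\in C^\infty_c(\R)$ let
$$
\nu_{f,g}[w](\lambda)=\frac1{2\pi}\int_\R w(t)e^{-i\lambda t}C_{f,g}(t)\diff t=\frac{1}{2\pi}(\widehat w*\nu_{f,g})(\lambda).
$$
Fix $w_1\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $w_R(t)=w_1(t/R)$. Then $\nu_{f,g}[w_R]\diff\lambda$ converges weakly to $\nu_{f,g}$ as $R\to\infty$, and
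\begin{equation}\label{eq:L1}
\|\nu_{f,g}[w_R]\|_{L^1(\R)}\ll\|f\|_2\|g\|_2 .
\end{equation}
The substitution $t=S_u\tau(p)$ gives
\begin{equation}\label{eq:Iu}
\nu_{f,g}[w](\lambda)=\frac1{2\pi}\int_\R I(u)\diff u,\qquad
I(u)=\int_Mw(S_u\tau)\,e^{-i\lambda S_u\tau}\,(\tau f)\circ\varphi_u\cdot\tau\bar g\diff\mu .
\end{equation}

\subsection{Nilflows}

Assume that $k\geq2$. The nilflow projects to a linear flow with velocity $\bar X\in\R^d$ on the abelianization $\T^d$, where $d\geq2$. It is ergodic, and then uniquely ergodic, if and only if the coordinates of $\bar X$ are rationally independent \cite{AGH}.

The central subgroup $\exp\g_k$ acts on $M$ through a torus $\cZ$, and $M/\cZ$ is a nilmanifold of step $k-1$. Let $L^2_*(M)$ and $C^\infty_*(M)$ consist of the functions with zero mean on the orbits of $\cZ$. We identify the characters of $\cZ$ with a lattice of linear forms $\chi$ on $\g_k$, in such a way that $V\in\g_k$ acts on the $\chi$-eigenspace as multiplication by $i\chi(V)$.

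Let $Y\in\g_{k-1}$ and $Z=[Y,X]\in\g_k$. Since $Z$ is central,
\begin{equation}\label{eq:comm}
\varphi_s\big(p\exp(yY+zZ)\big)=\varphi_s(p)\exp\big(yY+(z+sy)Z\big).
\end{equation}
In particular, $Y(f\circ\varphi_s)=(Yf+sZf)\circ\varphi_s$. We shall use the following condition.
\begin{itemize}
\item[(A1)] There is $c>0$ such that $|\chi(Z)|\geq c|\chi|^{-1/c}$ for all characters $\chi\neq0$.
\end{itemize}

The next lemma is a standard form of the relative mixing of nilflows.

\begin{lemma}\label{lem:two}
Assume (A1), and let $\psi\in C^\infty_*(M)$. The integral
$$
\sigma(\psi)^2:=\int_\R\la\psi\circ\varphi_s,\psi\ra\diff s
$$
converges absolutely, and
\begin{equation}\label{eq:two}
\|S_t\psi\|_2^2=\sigma(\psi)^2|t|+O(1),\qquad\Big\|\int_\R v(s)\,\psi\circ\varphi_s\diff s\Big\|_2\ll\|v\|_{L^2(\R)} .
\end{equation}
We have $\sigma(\psi)=0$ if and only if $\psi$ is an $L^2$-coboundary. If $\sigma(\psi)>0$, then $\sigma(Z^n\psi)>0$ for all $n\geq1$.
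\end{lemma}

\begin{proof}
By (A1), $Z$ is invertible on $C^\infty_*(M)$. By \eqref{eq:comm}, for smooth $g$,
$$
s\la\psi\circ\varphi_s,g\ra=-\la(Z^{-1}\psi)\circ\varphi_s,Yg\ra-\la(YZ^{-1}\psi)\circ\varphi_s,g\ra .
$$
Three applications give $\la\psi\circ\varphi_s,\psi\ra\ll\la s\ra^{-3}$, and \eqref{eq:two} follows by expanding the squares. If $\sigma(\psi)=0$, then $S_t\psi$ is bounded in $L^2$, and any weak limit point of $-\frac1T\int_0^TS_t\psi\diff t$ is a transfer function. The converse is clear. Finally, $\|S_t\psi\|^2_2=|\la S_tZ^n\psi,S_tZ^{-n}\psi\ra|$, so that $\sigma(\psi)^2\leq\sigma(Z^n\psi)\,\sigma(Z^{-n}\psi)$.
\end{proof}

\subsection{Admissible nilflows}

We fix the scales
$$
\ell_j=2^{j^2},\qquad L_j=2^j\ell_j\qquad(j\geq1).
$$
Note that $L_{j-1}=2^{-j}\ell_j$. For a real function $\psi$ we write $e_j=(S_{\ell_j}\psi)^2/\ell_j$.

\begin{definition}
The pair $(X,Y)$ is \emph{admissible} if $(\varphi_t)$ is ergodic and if (A1) and the following conditions hold.
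\begin{itemize}
\item[(A2)] For every real $\psi\in C^\infty_*(M)$ there is $C>0$ such that, for all $j,n\geq1$,
$$
\text{(a) }\ \|S_{2^j}\psi\|_4^4\leq Cj^24^j,\qquad
\text{(b) }\ \sum_{j\leq n}\|e_j\|_2^2\leq Cn^{5/4},
$$
$$
\text{(c) }\ \mu\big\{A_{L_j}e_j<\sigma(\psi)^2/2\big\}\leq Cj^{-2}.
$$
\item[(A3)] If $k=2$, there is $c>0$ with $\operatorname{dist}(n,\R\bar X)\geq c|n|^{-5/4}$ for all $n\in\Z^d\setminus\{0\}$.
\end{itemize}
\end{definition}

The next proposition is proved in Appendix \ref{sec:app}.

\begin{proposition}\label{prop:adm}
Let $(X,Y)$ satisfy (A1). For almost every $x\in\R$, if the nilflow generated by $X+xY$ is ergodic, then it satisfies (A2).
\end{proposition}

Theorems \ref{thm:main} and \ref{thm:all} will be deduced from this and from the following statement.

\begin{theorem}\label{thm:adm}
Let $(X,Y)$ be admissible, and let $\tau\in C^\infty(M)$ be positive, with $\sigma(\tau-\bar\tau)>0$. Then $(\varphi^\tau_t)$ has countable Lebesgue spectrum.
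\end{theorem}

The assumptions of Theorem \ref{thm:adm} are in force until the end of Section \ref{sec:mult}.

\section{Level sets of ergodic integrals}

We first show that a set must be small if the ergodic integrals between visits to it are much smaller than the square root of the time allowed. We choose a random point on an orbit, one scale at a time, and show that at many scales there is a fair chance of leaving a prescribed level.

\begin{proposition}\label{prop:level}
Let $\psi\in C^\infty_*(M)$ be real, with $\sigma=\sigma(\psi)>0$, and let $0<\gamma<1/2$. Let $L$ be large, and let $E\subset M$ be a Borel set such that
$$
|S_t\psi(p)|\leq L^{1/2-\gamma}\qquad\text{whenever } p\in E,\ \varphi_tp\in E,\ 0\leq t\leq L .
$$
Then $\mu(E)\ll(\log L)^{-1/16}$.
\end{proposition}

\begin{proof}
Let $j_0,\dots,j_1$ be the indices $j$ with $\ell_j\geq L^{1-\gamma}$ and $L_j\leq L/2$, and let $n$ be their number. Each of $j_0$, $j_1$, $n$ is comparable to $\sqrt{\log L}$. Choose independently $p$ with law $\mu$ and $t_j$ uniform in $[0,L_j]$. Put
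$$
s_j=t_j+\dots+t_{j_1},\qquad s_{j_1+1}=0,\qquad s=s_{j_0}\leq L .
$$
Let $s'$ be a copy of $s$, independent of everything else, and let $\xi=S_{s'}\psi(p)$. By the Cauchy--Schwarz inequality and the assumption on $E$,
$$
\mu(E)^2\leq\Prob(\varphi_sp\in E,\ \varphi_{s'}p\in E)\leq\Prob\big(|S_s\psi(p)-\xi|\leq L^{1/2-\gamma}\big).
$$
Let $I_j$ be the indicator of the event $|S_{s_j}\psi(p)-\xi|\leq\sigma\sqrt{\ell_j}/4$. We have $L^{1/2-\gamma}\leq\sigma\sqrt{\ell_j}/8$. Since $s-s_j\leq2L_{j-1}=2^{1-j}\ell_j$, it follows from \eqref{eq:two} that
$$
\Prob\big(|S_s\psi(p)-S_{s_j}\psi(p)|>\sigma\sqrt{\ell_j}/8\big)\ll2^{-j}.
$$
Therefore
\begin{equation}\label{eq:level}
\mu(E)^2\leq\Prob(I_j=1\text{ for all }j)+O(2^{-j_0}).
\end{equation}
Let $r_j$ be the conditional probability of $I_j=0$ given $p,s',t_{j+1},\dots,t_{j_1}$. Integrating successively in $t_{j_0},t_{j_0+1},\dots$ and using $(1-r)e^r\leq1$, we get
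\begin{equation}\label{eq:mart}
\E\prod_jI_je^{r_j}\leq1 .
\end{equation}

We now bound $\sum r_j$ from below. The point $p_j=\varphi_{s_{j+1}}p$ has law $\mu$. Let $K_j=A_{L_j}(e_j^2)(p_j)$, and let $\rho_j$ be the proportion of $t\in[0,L_j]$ for which $e_j(\varphi_tp_j)>\sigma^2/4$. If $t\leq L_j-\ell_j$ is such a time, then at least one of the choices $t_j=t$ and $t_j=t+\ell_j$ gives $I_j=0$. Hence $\rho_j\leq2r_j+2^{-j}$. On the other hand, if $A_{L_j}e_j(p_j)\geq\sigma^2/2$, the Cauchy--Schwarz inequality gives $\sigma^2/4\leq(\rho_jK_j)^{1/2}$.

By (A2)(b), (A2)(c) and Markov's inequality, outside an event of probability $O(n^{-1/4})$ we have $A_{L_j}e_j(p_j)\geq\sigma^2/2$ for all $j$, and $\sum K_j\leq n^{3/2}$. In that case $\sum1/K_j\geq\sqrt n$, and so $\sum r_j\geq c\sqrt n$ for some $c>0$. By \eqref{eq:mart}, the probability in \eqref{eq:level} is $O(n^{-1/4}+e^{-c\sqrt n})$. Thus $\mu(E)\ll n^{-1/8}$.
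\end{proof}

\section{Shearing at all times}

In this section $T$ is a large parameter. For $n\geq0$, $p\in M$, $b\in\R$ and a polynomial $P=P(s)$, put
$$
W^p_n(b)=T^{-1/2}S_{bT}(Z^n\tau)(p),\qquad J_n(P;p,b)=\int_0^bP(s)\diff W^p_n(s),
$$
$$
D_n(p,b)=\max_{0\leq i\leq n}|J_n(s^i;p,b)| .
$$
If $|b|\leq1$ and $P$ has bounded degree and coefficients, then \eqref{eq:comm} gives
\begin{equation}\label{eq:der}
(Y/T)^iZ^jJ_n(P;\cdot,b)=J_{n+i+j}(s^iP;\cdot,b)+O(T^{-1/2}).
\end{equation}
So $D_n$ measures the derivatives of order $n$ of $T^{-1/2}S_{bT}\tau$ along $Y/T$ and $Z$.

We fix the thresholds $\theta_n$, $\delta$ and the absolute constant $\eps>0$ by
$$
\theta_1=T^{-1/12},\qquad\theta_{n+1}=\theta_n^{1/40},\qquad\delta=\theta_{63}=T^{-1000\eps}.
$$

\begin{proposition}\label{prop:shear}
For every large $T$ there is a Borel set $B_T$ with $\mu(B_T)\ll(\log T)^{-1/16}$ such that, whenever $T^{-\eps}\leq|b|\leq1$ and $p,\varphi_{bT}p\notin B_T$,
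$$
D_1(p,b)\geq T^{-1/12}\qquad\text{and}\qquad D_2(p,b)\leq T^{1/6}.
$$
\end{proposition}

The proof has two steps. First we show that, for typical endpoints, if the first derivatives are small then so are all derivatives up to order $63$. Then we show that few points are endpoints of such a flat segment.

\subsection{Preliminaries}

Let $\cR$ be the set of $p$ such that
$$
|W^p_n(b)-W_n^p(b')|\leq T^\eps|b-b'|^{1/4}\qquad\text{for all }1\leq n\leq63\text{ and }b,b'\in[-3,3].
$$

\begin{lemma}\label{lem:reg}
We have $\mu(M\setminus\cR)\ll T^{-\eps}$. For $p\in\cR$, $1\leq n\leq63$ and every interval $I\subset[-3,3]$,
\begin{equation}\label{eq:hold}
\Big|\int_IP\diff W^p_n\Big|\leq T^\eps|I|^{1/4}\Big(\sup_I|P|+|I|\sup_I|P'|\Big).
\end{equation}
\end{lemma}

\begin{proof}
Note that $Z^n\tau\in C^\infty_*(M)$. Let $I\subset[-3T,3T]$ be a dyadic interval of length $2^j\geq2$. By (A2)(a),
$$
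\mu\Big\{\Big|\int_IZ^n\tau\circ\varphi_s\diff s\Big|>T^{\eps/2}(T|I|)^{1/4}\Big\}\ll j^22^jT^{-1-2\eps}.
$$
The union of all these sets has measure $O(T^{-2\eps}\log^3T)$. Any interval is a union of dyadic intervals of length at least $2$, at most two of each length, and of at most two intervals of length at most $2$. Hence the complement of the union lies in $\cR$ for large $T$. Integration by parts gives \eqref{eq:hold}.
\end{proof}

We also need a sublevel estimate. If $F$ is smooth and real, $V\in\g$ and $\alpha,\beta>0$, then
\begin{equation}\label{eq:sub}
\mu\{|F|\leq\alpha,\ |VF|\geq\beta\}\leq\pi\alpha\beta^{-2}\|V^2F\|_1 .
\end{equation}
This follows from the identity
$$
\int_M\frac{(VF)^2}{1+F^2/\alpha^2}\diff\mu=-\alpha\int_M\arctan(F/\alpha)\,V^2F\diff\mu .
$$

\subsection{From critical segments to flat segments}

\begin{lemma}\label{lem:sard}
Let $1\leq n<63$. There is a Borel set $B^{(n)}\supset M\setminus\cR$ of measure $O(T^{-\eps})$ with the following property. If $T^{-\eps}\leq|b|\leq1$, if $p,\varphi_{bT}p\notin B^{(n)}$ and if $D_n(p,b)\leq\theta_n$, then $D_{n+1}(p,b)\leq\theta_{n+1}$.
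\end{lemma}

\begin{proof}
Put $h=\theta_n^{1/2}$, so that $h^{1/20}=\theta_{n+1}\leq\delta$. Let $0\leq i\leq n-1$ and $l\in\{0,1\}$. Let $V=Z$ if $l=0$ and $V=Y/T$ if $l=1$. For $|b|\leq1$ define
$$
F_b=J_n\big(s^i(b-s);\cdot,b\big),\qquad G_b=J_{n+1}\big(s^{i+l}(b-s);\cdot,b\big).
$$
By \eqref{eq:der} and \eqref{eq:two}, we have $VF_b=G_b+O(T^{-1/2})$ and $\|V^2F_b\|_1\ll1$. Since the weights vanish at $s=b$,
$$
\partial_bF_b=J_n(s^i;\cdot,b),\qquad\partial_bG_b=J_{n+1}(s^{i+l};\cdot,b).
$$
Let $B^{(n)}$ be the union of $M\setminus\cR$ and of the sets
$$
\big\{|F_{b'}|\leq2T^\eps h^{5/4},\ |VF_{b'}|\geq h^{1/10}\big\},
$$
taken over all $i$, $l$ and $b'\in h\Z\cap[-1,1]$. By \eqref{eq:sub}, these sets have total measure
$$
\ll h^{-1}\cdot T^\eps h^{5/4}\cdot h^{-1/5}=T^\eps h^{1/20}\leq T^{-\eps}.
$$

Suppose that $p\notin B^{(n)}$, $|b|\leq1$ and $D_n(p,b)\ll h^2$. Then $F_b(p)$ and $\partial_bF_b(p)$ are $O(h^2)$. Choose $b'\in h\Z\cap[-1,1]$ with $|b-b'|\leq h$. By \eqref{eq:hold}, the derivative $\partial_bF$ varies between $b$ and $b'$ by at most $T^\eps h^{1/4}(1+O(h))$. Hence $|F_{b'}(p)|\leq2T^\eps h^{5/4}$, and therefore $|VF_{b'}(p)|<h^{1/10}$. As $\partial_bG\ll T^\eps$ on $\cR$, we obtain $G_b(p)\ll h^{1/10}$. In other words,
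\begin{equation}\label{eq:oneend}
J_{n+1}\big(s^i(b-s);p,b\big)\ll\theta_{n+1}^2\qquad\text{for }0\leq i\leq n .
\end{equation}

One polynomial is missing, and we get it from the other endpoint $q=\varphi_{bT}p$. For all $m$ and $P$,
$$
J_m(P;q,-b)=-J_m\big(P(s-b);p,b\big).
$$
Thus $D_n(q,-b)\ll h^2$, and \eqref{eq:oneend} applies to $(q,-b)$. For $i=0$ it says that $J_{n+1}(s;p,b)\ll\theta_{n+1}^2$. Now $1=b^{-1}((b-s)+s)$ and $s^{i+1}=bs^i-s^i(b-s)$. It follows that $D_{n+1}(p,b)\ll T^\eps\theta_{n+1}^2$, which gives the claim for large $T$.
\end{proof}

\subsection{Flat segments are rare}

\begin{lemma}\label{lem:flat}
Let $E$ be the set of $p$ such that $D_{63}(p,b)\leq\delta$ for some $b$ with $T^{-\eps}\leq|b|\leq1$. Then $\mu(E)\ll(\log T)^{-1/16}$.
\end{lemma}

\begin{proof}
Let $\psi=Z^{63}\tau$. By Lemma \ref{lem:two}, $\sigma(\psi)>0$. Define
$$
E_1=\big\{p\in E:\ \varphi_tp\in E\text{ and }|S_t\psi(p)|\geq\delta^{3/4}T^{1/2}\text{ for some }t\in[0,\delta T]\big\}.
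$$
Both $E$ and $E_1$ are compact. For $L=\delta T$ we have $\delta^{3/4}T^{1/2}=\delta^{1/4}L^{1/2}\leq L^{1/2-\eps}$. So Proposition \ref{prop:level} gives $\mu(E\setminus E_1)\ll(\log T)^{-1/16}$, and it remains to bound $\mu(E_1)$.

Fix $p\in\cR$, write $W=W^p_{63}$, and let $\mathcal E=\{a\in[0,2]:\varphi_{aT}p\in E\}$. For each $a\in\mathcal E$ choose $a^*$ with $T^{-\eps}\leq|a^*-a|\leq1$ and
\begin{equation}\label{eq:flat}
\int_a^{a^*}P\diff W\ll\delta\|P\|\qquad\text{whenever }\deg P\leq63 .
\end{equation}
Here $\|P\|$ is the largest modulus of a coefficient. Put $h=\delta^{1/32}$, and divide $\mathcal E$ into $O(h^{-2})$ classes according to the square of a grid of mesh $h$ which contains $(a,a^*)$.

We claim that, if $a$ and $c$ are in the same class, then
\begin{equation}\label{eq:class}
\int_a^cP\diff W\ll T^{64\eps}\delta\qquad\text{for }P=1\text{ and }P=s .
\end{equation}
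By Hermite interpolation, $P=P_1+P_2$, where $P_1$ and $P_2$ have degree at most $63$ and are divisible by $(s-a)^{32}$ and $(s-a^*)^{32}$ respectively. Rescaling the interval between $a$ and $a^*$ to unit length shows that $\|P_1\|,\|P_2\|\ll T^{63\eps}$. By \eqref{eq:flat} for $a$ and for $c$,
$$
\int_a^cP\diff W=\int_a^cP_1\diff W+\int_{a^*}^{c^*}P_2\diff W+O(T^{63\eps}\delta).
$$
By \eqref{eq:hold}, both integrals on the right are $O(T^{64\eps}h^{32})$. This proves \eqref{eq:class}.

For each $a\in[0,1]$ with $\varphi_{aT}p\in E_1$, choose $a'\in\mathcal E\cap[a,a+\delta]$ with $|W(a')-W(a)|\geq\delta^{3/4}$. We show that the classes of $a$ and $a'$ almost determine $a$. Let $(c,c')$ be another such pair, with $c$ in the class of $a$ and $c'$ in the class of $a'$. By \eqref{eq:class} and \eqref{eq:hold},
\begin{align*}
(a-c)\big(W(a')-W(a)\big)&=\int_a^{a'}(s-c)\diff W-\int_a^{a'}(s-a)\diff W\\
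&=\int_c^{c'}(s-c)\diff W-\int_a^{a'}(s-a)\diff W+O(T^{64\eps}\delta)\ll T^{64\eps}\delta .
\end{align*}
Hence $|a-c|\ll T^{64\eps}\delta^{1/4}$. There are $O(h^{-4})=O(\delta^{-1/8})$ pairs of classes, so
$$
\operatorname{Leb}\{a\in[0,1]:\varphi_{aT}p\in E_1\}\ll T^{64\eps}\delta^{1/8}=T^{-61\eps}.
$$
Integrating over $p$ and using Lemma \ref{lem:reg}, we obtain $\mu(E_1)\ll T^{-\eps}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shear}]
Let $B_T=E\cup B^{(1)}\cup\dots\cup B^{(62)}$, and let $p,b$ be as in the statement. If $D_1(p,b)\leq\theta_1$, then Lemma \ref{lem:sard} gives inductively $D_{63}(p,b)\leq\delta$, which contradicts $p\notin E$. Since $p\in\cR$, we also have $D_2(p,b)\ll T^\eps$ by \eqref{eq:hold}.
\end{proof}

\section{Countable Lebesgue spectrum}

We cut the spectral measure into pieces which correspond to the ranges of times $[R,R^{1+\eps}]$. These ranges grow doubly exponentially, so the logarithmic bound of Proposition \ref{prop:shear} is summable. This gives absolute continuity. The estimate is uniform enough to be applied to functions supported on thin flow boxes, and these give infinite multiplicity.

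\subsection{Absolute continuity}

Fix a compact interval $\Lambda\subset\R\setminus\{0\}$. Let
$$
R_i=\exp\big((1+\eps)^i\big),\qquad T_i=2R_{i+1}/\min\tau,\qquad w^{(i)}=w_{R_{i+1}}-w_{R_i}.
$$
For a given $i$, we let $v=(y,z)\in\R^2$ act on $M$ by
$$
p\cdot v=p\exp\big(T_i^{-4/3}yY+T_i^{-1/3}zZ\big).
$$
For a smooth function $f$, let $\|f\|_{(i)}$ be the supremum of the moduli of its derivatives of order at most $24$ along this action. Let $N_i(f)=(\operatorname{supp}f)\cdot[-1,1]^2$.

\begin{lemma}\label{lem:piece}
For every large $i$ there is a Borel function $\zeta_i\colon M\to[0,1]$ with $\|1-\zeta_i\|_1\ll(1+\eps)^{-i/16}$ such that, for all $f,g\in C^\infty(M)$,
\begin{multline*}
\|\nu_{f,g}[w^{(i)}]\|_{L^1(\Lambda)}\ll\|(1-\zeta_i)f\|_2\|g\|_2+\|f\|_2\|(1-\zeta_i)g\|_2\\
+T_i^{-1}\mu(N_i(g))\,\|f\|_{(i)}\|g\|_{(i)} .
\end{multline*}
The implied constants do not depend on $f$, $g$ or $i$.
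\end{lemma}

\begin{proof}
Write $T=T_i$ and $w=w^{(i)}$. Fix $\beta\in C^\infty_c(\R^2)$ with $\beta\geq\mathbf 1_{[-2,2]^2}$. Fix a smooth $\Phi\colon\R\to[0,1]$ with $\Phi(0)=1$ which vanishes on $[1,\infty)$. Define
$$
\zeta(p)=\zeta_i(p)=\Phi\Big(\int_{\R^2}\beta(v)\mathbf 1_{B_T}(p\cdot v)\diff v\Big).
$$
Then $\|1-\zeta\|_1\ll\mu(B_T)$, and $v\mapsto\zeta(p\cdot v)$ is smooth, with derivatives bounded independently of $p$ and $i$. By \eqref{eq:L1}, replacing $f,g$ with $\zeta f,\zeta g$ costs the first two terms of the estimate.

Consider \eqref{eq:Iu} for $\zeta f$ and $\zeta g$. The function $w$ is supported in $R_i\leq|t|\leq2R_{i+1}$, and $T^{1-\eps}$ is comparable to $R_i^{1-\eps^2}$. Hence $I(u)=0$ unless $T^{1-\eps}\leq|u|\leq T$. It is therefore enough to show that, for such $u$ and for $\lambda\in\Lambda$,
\begin{equation}\label{eq:goal}
I(u)\ll T^{-2}\mu(N_i(g))\,\|f\|_{(i)}\|g\|_{(i)} .
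\end{equation}
Let $H$ be the integrand of $I(u)$, and fix $\beta_0\in C_c^\infty((-1,1)^2)$ of integral $1$. By invariance of $\mu$,
$$
I(u)=\int_{N_i(g)}\int_{\R^2}\beta_0(v)H(p\cdot v)\diff v\diff\mu(p).
$$
Fix $p$ for which the inner integrand is not identically zero, say $H(p')\neq0$ with $p'\in p\cdot[-1,1]^2$. Then $\zeta(p')\neq0$ and $\zeta(\varphi_up')\neq0$. By \eqref{eq:comm},
\begin{equation}\label{eq:skew}
\varphi_u\big(p'\cdot(y,z)\big)=(\varphi_up')\cdot(y,z+yu/T).
\end{equation}
The map $(y,z)\mapsto(y,z+yu/T)$ preserves area and sends $[-1,1]^2$ into $[-2,2]^2$. So each of the conditions $p'\cdot v\in B_T$ and $\varphi_u(p'\cdot v)\in B_T$ defines a subset of $[-1,1]^2$ of area less than $1$. Consequently there is $v_0\in[-2,2]^2$ such that neither $p\cdot v_0$ nor $\varphi_u(p\cdot v_0)$ lies in $B_T$.

Let $\Theta(v)=S_u\tau(p\cdot v)$. By \eqref{eq:der},
$$
\partial_y^a\partial_z^{n-a}\Theta(v)=T^{-n/3}\big(T^{1/2}J_n(s^a;p\cdot v,u/T)+O(1)\big).
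$$
This is always $O(T^{1-n/3})$, and so it is bounded for $n\geq3$. By Proposition \ref{prop:shear}, the second derivatives are bounded at $v_0$, and $\xi=\nabla\Theta(v_0)$ satisfies $|\xi|\gg T^{1/12}$. Thus all derivatives of positive order of $\Theta(v)-\xi\cdot v$ are bounded on $[-2,2]^2$. The derivatives of $w(\Theta(v))$ are bounded too, since the $n$-th derivative of $w$ is $O(R_i^{-n})$ and $R_i\geq T^{2/3}$.

Using \eqref{eq:skew} once more, we conclude that $\beta_0(v)H(p\cdot v)$ is the product of $e^{-i\lambda\xi\cdot v}$ and of a function supported in $(-1,1)^2$ with $C^{24}$ norm $O(\|f\|_{(i)}\|g\|_{(i)})$. Since $|\lambda\xi|^{-24}\ll T^{-2}$, integration by parts gives \eqref{eq:goal}.
\end{proof}

\begin{proposition}\label{prop:ac}
The flow $(\varphi_t^\tau)$ has absolutely continuous spectrum on $L^2_0(M,\mu^\tau)$. For smooth $f,g$ and any large $i_0$, the density of $\nu_{f,g}$ on $\Lambda$ is
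\begin{equation}\label{eq:series}
\nu_{f,g}[w_{R_{i_0}}]+\sum_{i\geq i_0}\nu_{f,g}[w^{(i)}] .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:piece}, the $i$-th term of the series has norm $O((1+\eps)^{-i/32})$ in $L^1(\Lambda)$. The partial sums are the functions $\nu_{f,g}[w_{R_i}]$, which converge weakly to $\nu_{f,g}$. As $\Lambda$ is arbitrary, $\nu_{f,g}$ is absolutely continuous on $\R\setminus\{0\}$, with density \eqref{eq:series}. If $\int f\diff\mu^\tau=0$, there is no atom at $0$, by ergodicity. Finally, smooth functions are dense and the absolutely continuous subspace is closed.
\end{proof}

\subsection{Infinite multiplicity}\label{sec:mult}

\begin{proof}[Proof of Theorem \ref{thm:adm}]
By Proposition \ref{prop:ac} and the spectral theorem,
$$
L^2_0(M,\mu^\tau)=\int^\oplus_\R\mathcal H_\lambda\diff\lambda ,
$$
where the flow acts on the separable space $\mathcal H_\lambda$ by $e^{i\lambda t}$. We must show that $\dim\mathcal H_\lambda\geq N$ for almost every $\lambda\in\Lambda$, for any fixed $N$ and $\Lambda$. Given $f_1,\dots,f_N$, let $\rho_{ab}$ be the density of $\nu_{f_a,f_b}$ on $\Lambda$. The matrix $(\rho_{ab}(\lambda))$ is the Gram matrix of $N$ vectors of $\mathcal H_\lambda$. So it suffices to make it invertible outside a subset of $\Lambda$ of arbitrarily small measure.

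Fix a small $r_0>0$, and let $\vartheta\in\T^d$. Consider the points $p\in M$ which project to $\vartheta+h+u\bar X$, with $h\in\bar X^\perp$ and $|h|,|u|<r_0$. For these points put $h(p)=h$ and $s(p)=S_u\tau(\varphi_{-u}p)$. Thus $s$ is the time elapsed under $(\varphi_t^\tau)$ since crossing the section $\{u=0\}$. The functions $h$ and $s$ have derivatives bounded uniformly in $\vartheta$. The function $h$ is constant along $Z$, and also along $Y$ if $k\geq3$. On this flow box, $\mu^\tau$ is the product of $\diff s$ and of a measure on the section whose image under $h$ is $|\bar X|\diff h$.

Fix a real $\eta\in C_c^\infty(\R)$, supported in $|s|<\frac12r_0\min\tau$, with $\widehat\eta\neq0$ on $\Lambda$. Fix smooth orthonormal functions $\phi_1,\dots,\phi_N$ supported in the unit ball of $\bar X^\perp$. Let $i_0$ be large and $R=R_{i_0}$. For a radius $r$ to be chosen, define
$$
f_a=\eta(s)\,\phi_a(h/r),
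$$
extended by zero outside the flow box.

Suppose that an orbit of $(\varphi^\tau_t)$ returns to $\{u=0,\ |h|\leq r\}$ at a time $0<|t|\leq3R$. Then there is $n\in\Z^d$ with $0<|n|\ll R$ and $\operatorname{dist}(n,\R\bar X)\leq2r$. We choose $r$ so that this is impossible. If $k=2$, we take $r=R^{-4/3}$ and use (A3). If $k\geq3$, we take any sufficiently small $r$, using that $\R\bar X$ contains no non-zero integer vector. For $|t|\leq2R$ we then have
$$
C_{f_a,f_b}(t)=|\bar X|\,r^{d-1}\delta_{ab}\int_\R\eta(s+t)\eta(s)\diff s,
$$
and so $\nu_{f_a,f_b}[w_R]=\frac{|\bar X|}{2\pi}r^{d-1}\delta_{ab}|\widehat\eta|^2$.

For $i\geq i_0$ we have
$$
\|f_a\|_2^2\ll r^{d-1},\qquad\mu(N_i(f_a))\ll r^{d-1},\qquad\|f_a\|_{(i)}\ll1 .
$$
For $k\geq3$ this holds because $h$ is constant along $Y$ and $Z$. For $k=2$ it holds because $Zh=0$ and $T_i^{-4/3}\leq r$. Moreover, for each $p$, the set of $\vartheta$ for which $f_a(p)\neq0$ has measure $O(r^{d-1})$. Hence
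$$
\int_{\T^d}\|(1-\zeta_i)f_a\|_2^2\diff\vartheta\ll r^{d-1}(1+\eps)^{-i/16}.
$$
We can therefore choose $\vartheta$ so that
$$
\sum_{a\leq N}\sum_{i\geq i_0}\|(1-\zeta_i)f_a\|_2\ll r^{(d-1)/2}(1+\eps)^{-i_0/32}.
$$
Now \eqref{eq:series} and Lemma \ref{lem:piece} give
$$
\Big\|r^{1-d}\rho_{ab}-\frac{|\bar X|}{2\pi}\delta_{ab}|\widehat\eta|^2\Big\|_{L^1(\Lambda)}\ll(1+\eps)^{-i_0/32}.
$$
Since $|\widehat\eta|$ is bounded below on $\Lambda$, the matrix $(\rho_{ab})$ is invertible outside a set whose measure tends to $0$ as $i_0\to\infty$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:all}}

It remains to treat generators which come from a quotient of smaller step. In that case the shear in the fibres is linear, as for skew products of non-zero degree; compare \cite{ILR,TdA2}.

\begin{lemma}\label{lem:ext}
Assume that $k\geq2$, that $(\varphi_t)$ is ergodic and that (A1) holds. If $\tau=\bar\tau$, then $(\varphi_t^\tau)$ has absolutely continuous spectrum on $L^2_*(M)$.
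\end{lemma}

\begin{proof}
The smooth functions $f$ with $Zf=imf$ for some real $m\neq0$ span a dense subspace of $L^2_*(M)$. Consider \eqref{eq:Iu} for such an $f$, with $g=f$, $w=w_R$ and $\lambda$ in a bounded set. Fix $\beta\in C_c^\infty(\R)$ of integral $1$. By \eqref{eq:comm},
$$
I(u)=\int_M\int_\R e^{i(muy-\lambda\Theta(y))}a(y)\diff y\diff\mu(p),
$$
where $\Theta(y)=S_u\tau(p\exp yY)$ and
$$
a(y)=\beta(y)\,w_R(\Theta(y))\,(\tau f)(\varphi_u(p)\exp yY)\,(\tau\bar f)(p\exp yY).
$$
Since $Z\tau=0$, we have $\Theta^{(n)}(y)=S_u(Y^n\tau)(p\exp yY)$. For $n\geq1$ this is $o(|u|)$ uniformly, by unique ergodicity. The derivatives of $a$ are bounded uniformly in $u$ and $R$, because $a$ vanishes unless $|u|\ll R$. Two integrations by parts give $I(u)\ll\la u\ra^{-2}$. Hence $\nu_{f,f}[w_R]$ is locally bounded, uniformly in $R$, and $\nu_{f,f}$ is absolutely continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
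We use induction on $k$. If $k=1$ and $X$ is Diophantine, then $\tau-1$ is a smooth coboundary, by Fourier series.

Let $k\geq2$. We first find $Y$ such that $(X,Y)$ is admissible for almost every $X$. Since $[\g_{k-1},\g]=\g_k$, the bilinear form $(X,Y)\mapsto\chi([Y,X])$ has norm $\gg|\chi|$. So, in any fixed ball of $\g\times\g_{k-1}$, the set where its modulus is less than $\alpha$ has measure $O(\sqrt\alpha)$, uniformly in $\chi\neq0$. By the Borel--Cantelli lemma, (A1) holds for almost every pair. Fix $Y$ such that it holds for almost every $X$.

Almost every $X$ is ergodic. Almost every $X$ satisfies (A3), because the directions with $\operatorname{dist}(n,\R\bar X)<|n|^{-5/4}$ have measure $O(|n|^{-9(d-1)/4})$, which is summable over $\Z^d\setminus\{0\}$. The set of $X$ which satisfy (A1) but not (A2) is the projection of a Borel subset of $\g\times C^\infty_*(M)$, and so it is Lebesgue measurable. It is null by Proposition \ref{prop:adm} and Fubini's theorem along the lines $X+\R Y$.

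Now let $X$ be such that $(X,Y)$ is admissible and the theorem holds for the image of $X$ in $\g/\g_k$. This is a set of full measure. Let $\tau\in C^\infty(M)$ be positive.

\textbf{Case A.} If $\sigma(\tau-\bar\tau)>0$, we conclude by Theorem \ref{thm:adm}.

\textbf{Case B.} If $\sigma(\tau-\bar\tau)=0$, then $\tau-\bar\tau$ is an $L^2$-coboundary by Lemma \ref{lem:two}, and $(\varphi^\tau_t)$ is isomorphic to $(\varphi^{\bar\tau}_t)$. Apply the inductive hypothesis to $\bar\tau$ on $M/\cZ$. If $\bar\tau-1$ is an $L^2$-coboundary, so is $\tau-1$. Otherwise $(\varphi^{\bar\tau}_t)$ has countable Lebesgue spectrum on the $\cZ$-invariant functions of zero mean. On their orthogonal complement $L^2_*(M)$ the spectrum is absolutely continuous, by Lemma \ref{lem:ext}. The direct sum has countable Lebesgue spectrum.
\end{proof}

\begin{remark}\label{rem:crit}
Write $\tau=\tau_1+\dots+\tau_k$, where $\tau_1+\dots+\tau_i$ is the average of $\tau$ along the orbits of $\exp\g_{i+1}$. The proof shows that the second alternative of Theorem \ref{thm:main} holds exactly when $\int_\R\la\tau_i\circ\varphi_t,\tau_i\ra\diff t\neq0$ for some $i\geq2$. For $k\geq2$ this condition is open and dense, since $\sigma$ is a non-zero continuous seminorm on $C^\infty_*(M)$. To see that it is non-zero, take $\psi\neq0$ with $Z\psi=im\psi$, $m\neq0$. Translating $\psi$ by $\exp yY$ multiplies its correlation function by $e^{-imyt}$, so some translate has $\sigma>0$.
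\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Choose $V\in\g_{k-2}$ such that $Y=[V,X]$ satisfies $Z=[Y,X]\neq0$. Since $\g_k=\R Z$, condition (A1) holds, and (A3) is void. For every $x$ we have
$$
\operatorname{Ad}(\exp xV)X\in X+xY+\R Z,
$$
and the term along $Z$ can be removed by a further conjugation by an element of $\exp\R Y$. So the nilflows generated by $X$ and by $X+xY$ are conjugate by a right translation of $M$. Right translations preserve $\mu$ and $C^\infty_*(M)$. By Proposition \ref{prop:adm}, it follows that $X$ itself satisfies (A2). We conclude by Lemma \ref{lem:two} and Theorem \ref{thm:adm}.
\end{proof}

\begin{remark}\label{rem:ex}
The suspension with roof $1$ of the skew-shift in the introduction is an ergodic nilflow with $k=3$, $\dim\g_3=1$ and $\operatorname{ad}_X^2\neq0$; see \cite{Rav1}. Let $\eta\in C_c^\infty(0,1)$ be non-negative with integral $1$. The special flow under $2+\cos2\pi x_3$ is the time-change by $\tau(x,s)=1+\eta(s)(1+\cos2\pi x_3)$, which can be normalized by a linear rescaling of time. Here $\tau-\bar\tau=\eta(s)\cos2\pi x_3$. The iterates of $\cos2\pi x_3$ under the skew-shift are pairwise orthogonal, so $\sigma(\tau-\bar\tau)>0$ and Theorem \ref{thm:all} applies.
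\end{remark}

\section{Appendix: fourth moments of ergodic integrals}\label{sec:app}

Here we prove Proposition \ref{prop:adm}. Moving the initial point along $Y$ twists an ergodic integral by a linear phase, and moving $X$ along $Y$ twists it by a quadratic phase. We can therefore imitate the classical computation of the fourth moment of quadratic Weyl sums.

\subsection{Preliminaries}

We work with functions $F(p,x)$ on $M\times\R$. In this section $\varphi_s$ denotes the flow $(p,x)\mapsto(p\exp s(X+xY),x)$, and $S_t$, $A_t$ refer to this flow. Fix a non-negative $\omega\in C_c^\infty(\R)$ and put
$$
\E F=\int_\R\int_MF(p,x)\,\omega(x)\diff\mu(p)\diff x .
$$
This integral is invariant under the flow. From $\exp s(X+xY)=\exp(sX)\exp(sxY+\frac12s^2xZ)$ we get
\begin{equation}\label{eq:ext}
Y(F\circ\varphi_s)=(YF+sZF)\circ\varphi_s,\qquad
\partial_x(F\circ\varphi_s)=\big(\partial_xF+sYF+\tfrac12s^2ZF\big)\circ\varphi_s .
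\end{equation}

Let $(f_a)_{a\geq1}$ be an orthonormal basis of $L^2_*(M)$ made of joint eigenfunctions of $\cZ$ and of the Laplacian of a left-invariant metric, ordered by Laplace eigenvalue. Write $Zf_a=im_af_a$. By Weyl's law and the Sobolev embedding, the characters of the $f_a$ and each of their $C^r$ norms grow at most polynomially in $a$. The coefficients of a smooth function decay faster than any power of $a$. By (A1), the numbers $|m_a|^{-1}$, and $|m_a-m_b|^{-1}$ when $m_a\neq m_b$, are polynomially bounded.

In the next two lemmas $f=f_a$ and $g=f_b$, and \emph{all implied constants are at most $C(ab)^C$}, with $C$ independent of $a$ and $b$.

\subsection{A four-point estimate}

\begin{lemma}\label{lem:four}
Assume that $m_a=m_b=m$, and let $q_h=f\circ\varphi_h\cdot\bar g$. Let $H\geq0$, and let $v(s,h)$ be bounded by $1$ and supported where $0\leq s\leq L$ and $H\leq|h|\leq\ell$. Then
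\begin{equation}\label{eq:four}
\E\Big|\iint v(s,h)\,q_h\circ\varphi_s\diff s\diff h\Big|^2\ll L\ell+\frac{L^2}{\la H\ra}.
\end{equation}
Moreover, for every $a$ and $\ell\geq1$,
\begin{equation}\label{eq:L4}
\E|S_\ell f|^4\ll\ell^2,\qquad\E|YS_\ell f|^4\ll\ell^6 .
\end{equation}
\end{lemma}

\begin{proof}
Consider
$$
c(h,h',u)=\E\big[q_h\cdot\overline{q_{h'}\circ\varphi_u}\big]
=\E\big[f\circ\varphi_h\cdot\bar g\cdot\bar f\circ\varphi_{u+h'}\cdot g\circ\varphi_u\big].
$$
Put $\Sigma_1=h-h'$, $\Sigma_2=h^2-h'^2-2uh'$ and $R=1+|h|+|h'|+|u|$. By \eqref{eq:ext}, applying $Y$ to the product multiplies it by $im\Sigma_1$ and adds products of the same type, in which one function is replaced by its $Y$-derivative. Applying $\partial_x$ multiplies it by $im\Sigma_2/2$ and adds such products with coefficients of modulus at most $R$.

We integrate by parts four times along $Y$ if $|\Sigma_1|\geq1$, and twice in $x$ if $|\Sigma_2|\geq R$; in the latter case derivatives may also fall on $\omega$. This gives
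$$
c(h,h',u)\ll\la\Sigma_1\ra^{-4}\la\Sigma_2/R\ra^{-2}.
$$
Next, $\min(|u|,|h'|)\ll\la\Sigma_1\ra\la\Sigma_2/R\ra$. This is clear if $\max(|u|,|h'|)\leq\la\Sigma_1\ra$. Otherwise $R\leq4\max(|u|,|h'|)$, and it follows from $2|uh'|\leq|\Sigma_2|+R|\Sigma_1|$. Therefore
$$
c(h,h',u)\ll\la h-h'\ra^{-2}\big(\la u\ra^{-2}+\la h'\ra^{-2}\big).
$$
The left side of \eqref{eq:four} is at most $L$ times the integral of $|c|$ over $|u|\leq L$ and $H\leq|h|,|h'|\leq\ell$. This proves \eqref{eq:four}.

Taking $g=f$, $H=0$ and $L=\ell$, we get $\E|\int_0^\ell v(s)f\circ\varphi_s\diff s|^4\ll\ell^2$ whenever $|v|\leq1$. The same proof applies to $Yf$. Since $YS_\ell f=\int_0^\ell(Yf+imsf)\circ\varphi_s\diff s$, we obtain \eqref{eq:L4}.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $F_{ab,j}=\ell_j^{-1}S_{\ell_j}f_a\cdot\overline{S_{\ell_j}f_b}$. There is a continuous function $Q_{ab}$ on $M\times\R$ with $Q_{ab}\ll1$ such that, for all $j\geq1$,
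$$
\E\big|A_{L_j}(F_{ab,j}-Q_{ab})\big|^2\ll2^{-j/2}.
$$
\end{lemma}

\begin{proof}
Write $F=F_{ab,j}$, $\ell=\ell_j$ and $L=L_j=2^j\ell$.

\textbf{Case A.} Suppose that $m_a\neq m_b$, and take $Q_{ab}=0$. We have $ZF=i(m_a-m_b)F$. By \eqref{eq:L4}, $\E|F|^2\ll1$ and $\E|YF|^2\ll\ell^2$. One integration by parts along $Y$ gives
$$
\E[F\circ\varphi_u\cdot\bar F]\ll\min(1,\ell/|u|)\leq(\ell/|u|)^{1/2}.
$$
Hence $\E|A_LF|^2\ll(\ell/L)^{1/2}=2^{-j/2}$.

\textbf{Case B.} Suppose that $m_a=m_b=m$. Then
$$
A_LF=\frac1L\iint v(s,h)\,q_h\circ\varphi_s\diff s\diff h,\qquad
v(s,h)=\frac1\ell\operatorname{Leb}\{t\in[0,L]:s,s+h\in[t,t+\ell]\}.
$$
The weight $v$ is bounded by $1$ and supported where $0\leq s\leq L+\ell$ and $|h|\leq\ell$. There it equals $1-|h|/\ell$ if $\ell\leq s\leq L$. Put $H=2^{j/2}$. By \eqref{eq:four}, the part of the integral with $|h|>H$ has mean square $O(\ell/L+1/H)=O(2^{-j/2})$. The remaining part equals
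$$
\int_{-H}^HA_Lq_h\diff h+O\Big(\frac{H\ell}L+\frac{H^2}\ell\Big),
$$
and the error here is $O(2^{-j/2})$.

Fix $\beta\in C_c^\infty(\R)$ of integral $1$, and define
$$
q^0_h(p,x)=\int_\R\beta(y)\,q_h(p\exp yY,x)\diff y .
$$
By \eqref{eq:comm}, $q_h(p\exp yY,x)$ is $e^{imhy}$ times a function with bounded derivatives in $y$. Thus $q_h^0\ll\la h\ra^{-2}$. We set $Q_{ab}=\int_\R q^0_h\diff h$; the part with $|h|>H$ is $O(2^{-j/2})$.

It remains to bound $A_L(q_h-q_h^0)$ for $|h|\leq H$. We have $q_h-q^0_h=Y\tilde q$, where
$$
\tilde q(p,x)=-\int_\R\beta(y)\int_0^yq_h(p\exp y'Y,x)\diff y'\diff y .
$$
The functions $\tilde q$ and $Y\tilde q$ are $O(1)$, and their derivatives in $x$ are $O(H^2)$. Since $Z\tilde q=0$, formula \eqref{eq:ext} reads
$$
u\,(Y\tilde q)\circ\varphi_u=\partial_x(\tilde q\circ\varphi_u)-(\partial_x\tilde q)\circ\varphi_u .
$$
Integration by parts in $x$ gives $\E[(Y\tilde q)\circ\varphi_u\cdot\overline{Y\tilde q}]\ll\min(1,H^2/|u|)$. Hence $\E|A_LY\tilde q|^2\ll HL^{-1/2}$. After integration over $|h|\leq H$, the mean square is $O(H^3L^{-1/2})=O(2^{-j/2})$.
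\end{proof}

\subsection{Proof of Proposition \ref{prop:adm}}

\begin{proof}
For fixed $x$, with norms taken on $M$, consider
$$
\Xi_{ab}(x)=\sum_{j\geq1}\Big(\frac{\|S_{2^j}f_a\|_4^4}{j^24^j}+\frac{\|S_{\ell_j}f_a\|_4^4}{j^{5/4}\ell_j^2}+j^2\big\|A_{L_j}(F_{ab,j}-Q_{ab})\big\|_2^2\Big).
$$
By \eqref{eq:L4} and Lemma \ref{lem:energy}, $\int\Xi_{ab}\,\omega\diff x\leq C(ab)^C$. So $\sum_{a,b}(ab)^{-C-2}\,\Xi_{ab}(x)$ is finite for almost every $x$ with $\omega(x)>0$. Fix such an $x$ for which the flow is ergodic. Then $\Xi_{ab}(x)$ grows at most polynomially in $ab$.

Let $\psi=\sum c_af_a\in C^\infty_*(M)$ be real. Since the $c_a$ decay rapidly, Minkowski's inequality gives
$$
\sum_j\frac{\|S_{2^j}\psi\|_4^4}{j^24^j}<\infty,\qquad\sum_j\frac{\|e_j\|_2^2}{j^{5/4}}<\infty,\qquad\|A_{L_j}(e_j-Q)\|_2=O(1/j),
$$
where $Q=\operatorname{Re}\sum c_a\bar c_bQ_{ab}(\cdot,x)$ is continuous. The first two bounds imply (A2)(a) and (A2)(b).

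Since $[Y,X+xY]=Z$, Lemma \ref{lem:two} applies to this flow. Together with the third bound, it gives
$$
\int_MQ\diff\mu=\lim_j\int_Me_j\diff\mu=\sigma(\psi)^2 .
$$
If $\sigma(\psi)=0$, then (A2)(c) is trivial. Otherwise, unique ergodicity shows that $A_{L_j}Q\geq\frac34\sigma(\psi)^2$ everywhere for large $j$, and (A2)(c) follows from Chebyshev's inequality. As $\omega$ is arbitrary, the proposition is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGH} L. Auslander, L. Green, F. Hahn, \emph{Flows on homogeneous spaces}, Ann. of Math. Studies 53, Princeton Univ. Press, 1963.

\bibitem{AFRU} A. Avila, G. Forni, D. Ravotti, C. Ulcigrai, \emph{Mixing for smooth time-changes of general nilflows}, Adv. Math. 385 (2021); arXiv:1905.11628.

\bibitem{AFU} A. Avila, G. Forni, C. Ulcigrai, \emph{Mixing for time-changes of Heisenberg nilflows}, J. Differential Geom. 89 (2011), 369--410.

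\bibitem{Bul} E. V. Bulinskaya, \emph{On the mean number of crossings of a level by a stationary Gaussian process}, Theory Probab. Appl. 6 (1961), 435--438.

\bibitem{Fay} B. Fayad, \emph{Smooth mixing flows with purely singular spectra}, Duke Math. J. 132 (2006), 371--391.

\bibitem{FFK} B. Fayad, G. Forni, A. Kanigowski, \emph{Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. 34 (2021), 747--813.

\bibitem{FK1} G. Forni, A. Kanigowski, \emph{Time-changes of Heisenberg nilflows}, Ast\'erisque 416 (2020), 253--299.

\bibitem{FK2} G. Forni, A. Kanigowski, \emph{Multiple mixing and disjointness for time changes of bounded-type Heisenberg nilflows}, J. \'Ec. polytech. Math. 7 (2020), 63--91.

\bibitem{FU} G. Forni, C. Ulcigrai, \emph{Time-changes of horocycle flows}, J. Mod. Dyn. 6 (2012), 251--273.

\bibitem{ILR} A. Iwanik, M. Lema\'nczyk, D. Rudolph, \emph{Absolutely continuous cocycles over irrational rotations}, Israel J. Math. 83 (1993), 73--95.

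\bibitem{KR1} A. Kanigowski, D. Ravotti, \emph{Polynomial 3-mixing for smooth time-changes of horocycle flows}, arXiv:1909.08799.

\bibitem{KR2} A. Kanigowski, D. Ravotti, \emph{Multiple mixing for parabolic systems}, arXiv:2410.13686.

\bibitem{Kat} A. Katok, \emph{Combinatorial constructions in ergodic theory and dynamics}, University Lecture Series 30, Amer. Math. Soc., 2003.

\bibitem{KT} A. Katok, J.-P. Thouvenot, \emph{Spectral properties and combinatorial constructions in ergodic theory}, Handbook of Dynamical Systems 1B, Elsevier, 2006, 649--743.

\bibitem{Mar} B. Marcus, \emph{Ergodic properties of horocycle flows for surfaces of negative curvature}, Ann. of Math. 105 (1977), 81--105.

\bibitem{Rav1} D. Ravotti, \emph{Mixing for suspension flows over skew-translations and time-changes of quasi-abelian filiform nilflows}, Ergodic Theory Dynam. Systems 39 (2019); arXiv:1706.09385.

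\bibitem{Rav2} D. Ravotti, \emph{Mixing asymptotics for time-changes of horocycle flows}, arXiv:2512.01488.

\bibitem{TdA1} R. Tiedra de Aldecoa, \emph{Spectral analysis of time changes of horocycle flows}, J. Mod. Dyn. 6 (2012), 275--285.

\bibitem{TdA2} R. Tiedra de Aldecoa, \emph{Commutator methods for the spectral analysis of uniquely ergodic dynamical systems}, arXiv:1208.3784.

\bibitem{Wol} T. Wolff, \emph{Recent work connected with the Kakeya problem}, Prospects in Mathematics (Princeton, 1996), Amer. Math. Soc., 1999, 129--162.

\end{thebibliography}

\end{document}
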